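\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\QED}
\def\QED{\hfill \ \rule{0.5em}{0.5em}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\fsl}{\mathfrak{sl}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Congruence groups and gate sets\\ of almost logarithmic diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for fixed $d$ and $q$, every Cayley graph of
$G_n=SL_d(\F_q[t]/(t^n))$ has diameter at most $(\log|G_n|)^{1+o(1)}$. The
same bound holds for $SL_2(\Z/p^n\Z)$, $p$ odd, if a generator has order $8$.
In $SU(d)$ we obtain a polynomial time Solovay--Kitaev algorithm with exponent
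$1+o(1)$ for every universal gate set that contains the phase gate. In each
case the exponent $1$ is best possible.
\end{abstract}

For a generating set $X$ of a finite group $G$, write $\diam(G,X)$ for the
least $\ell$ such that the words of length at most $\ell$ in $X\cup X^{-1}$
exhaust $G$. Its largest value over all $X$ is the \emph{worst diameter}
$\diam_{\max}(G)$. By counting words, the worst diameter of a group with
boundedly many generators is at least a constant times $\log|G|$.

Lubotzky asked whether this order of magnitude is ever attained. Ab\'ert and
Babai \cite{AB} showed that it is, by the wreath products $C_2\wr C_p$.
Logarithmic bounds have since been proved for $SL_2(p)$ and other simple groups
of bounded rank, outside a sparse set of primes \cite{BrG,BB}.

Much less is known for the groups in which the question was first studied, the
congruence quotients of $SL_d$ over a discrete valuation ring. Gamburd and
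Shahshahani \cite{GS} and Dinai \cite{dinai} proved poly-logarithmic bounds for
$SL_2(\Z/p^n\Z)$. Bradford \cite{brad1,brad2} treated further families,
including rings of positive characteristic, and \cite{EMST} contains a general
bound in terms of composition factors and abelian sections. All these bounds
have exponents well above $1$. Spectral methods \cite{BG1} do give logarithmic
diameter, but only for the reductions of a fixed set of integer matrices.

We determine the exponent in positive characteristic.

\begin{theorem}\label{thm:charp}
For every $d\ge2$ and every prime power $q$ there is a constant $A$ such that,
for all $n\ge2$,
\[
\diam_{\max}\bigl(SL_d(\F_q[t]/(t^n))\bigr)\le n\,e^{A\sqrt{\log n}}.
\]
\end{theorem}

The logarithm of the order of this group is proportional to $n$, up to a
bounded error, and the group has boundedly many generators. So its worst
diameter is $(\log|G|)^{1+o(1)}$.

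In characteristic zero we need one generator of a special kind. The other
generators remain arbitrary.

\begin{theorem}\label{thm:padic}
For every odd prime $p$ there is a constant $A$ such that the following holds
for all $n\ge2$. If $X$ generates $SL_2(\Z/p^n\Z)$ and contains an element of
order $8$, then
\[
\diam\bigl(SL_2(\Z/p^n\Z),X\bigr)\le n\,e^{A\sqrt{\log n}}.
\]
\end{theorem}

Such elements exist when $p\equiv\pm1\pmod 8$.

The archimedean form of the problem is the compilation of quantum gates. Let a
finite set $X$ generate a dense subgroup of $SU(d)$. The task is to approximate
a given matrix to within $2^{-n}$, in operator norm, by a short word in
$X\cup X^{-1}$. A volume count shows that length proportional to $n$ is needed.
The Solovay--Kitaev algorithm achieves length $n^{O(1)}$ (see \cite{DN}). The
best exponent we know of for general $X$ is due to Kuperberg \cite{kup}, who
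obtains every exponent above $1.44042\ldots$ If the entries of $X$ are
algebraic then words of length $O(n)$ exist \cite{BG2}, but the proof does not
find them. Efficient methods with exponent $1$ are known for special arithmetic
gate sets, such as Clifford${}+T$ \cite{RS}.

Call a unitary matrix a \emph{quarter-turn} if it has exactly two distinct
eigenvalues and their ratio is $\pm i$. The phase gate $\diag(1,i)$, acting on
one of several qubits and rescaled to have determinant $1$, is an example. So
is the square root of the swap gate.

\begin{theorem}\label{thm:unitary}
Let $X$ be a finite set generating a dense subgroup of $SU(d)$, and suppose
this subgroup contains a quarter-turn. Then for $n\ge2$, every element of
$SU(d)$ is within $2^{-n}$ of a word of length at most
\[
C\,n\,e^{A\sqrt{\log n}},
\]
where $A$ depends only on $d$, and $C$ depends on $X$. If the entries of the
gates and of the target can be computed to $k$ bits in time polynomial in $k$,
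then such a word can be found in time polynomial in $n$.
\end{theorem}

In particular, every universal gate set that extends the Clifford gates can be
compiled efficiently with the optimal exponent. No arithmetic or Diophantine
condition is placed on the additional gates.

All three proofs improve an approximation one block of digits at a time. Each
correction is a product of conjugates of an element close to the identity,
which we call a seed. This scheme follows Kuperberg \cite{kup}. His seeds are
higher commutators, and these cost about $\nu^{1.44}$ letters for $\nu$ digits.
The new point is that, under our hypotheses, the number of digits of a seed can
be multiplied by a large $N$ at a cost of only $O(N)$ times its length. In
characteristic $p$ we use $p$-th powers. (Powers were brought into the
Solovay--Kitaev procedure by Bradford \cite{brad2}, with a larger resulting
exponent.) Given a quarter-turn, we use a word that contains its argument twice
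and squares a certain quantity exactly. This word is a relative of Grover's
fixed-point search \cite{grover} and of Reichardt's sequences \cite{reich}.

\bigskip

We write $|w|$ for the length of a word $w$, and do not distinguish a word from
its value. In each setting $f(n)$ will be the length needed to approximate
every element to $n$ digits, and we shall prove inequality (\ref{eq:rec}) below
for it. We begin by solving this inequality.

\begin{lemma}\label{lem:rec}
Let $b,c\ge2$ be integers and put $n_0=2bc^2$. Let
$f:\{1,2,\dots\}\to[1,\infty]$ be nondecreasing, and suppose that
\begin{equation}\label{eq:rec}
f(LN)\le cL\bigl(f(cN)+Nf(cL)\bigr)
\end{equation}
for all integers $L\ge c$ and all powers $N\ge c$ of $b$. Then
\[
f(n)\le f(n_0)\,n\,e^{A\sqrt{\log n}}\qquad(n\ge2),
\]
where $A$ depends only on $b$ and $c$.
\end{lemma}

\begin{proof}
We may assume $f(n_0)<\infty$. Put $f(x)=f(\lfloor x\rfloor)$ for real $x\ge1$.
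Given an integer $L\ge c$ and $x\ge cL$, let $N$ be the least power of $b$ with
$LN\ge x$. Then $c\le N<bx/L$, so (\ref{eq:rec}) gives
\begin{equation}\label{eq:rec2}
f(x)\le cL\,f(bcx/L)+bcx\,f(cL).
\end{equation}

First take $L=2bc$. For $x\ge n_0$ we get
$f(x)\le n_0f(x/2)+bcx\,f(n_0)$. Choose $a$ with $2^a\ge2n_0$. Induction on
$\lfloor\log_2x\rfloor$ gives
\[
f(x)\le f(n_0)\,x^a\qquad(x\ge1),
\]
because $n_0(x/2)^a\le x^a/2$ and $bcx\le x^a/2$ for $x\ge n_0$.

Now fix $n\ge2$ and take $L=bc\lceil e^{\sqrt{\log n}}\rceil$. Put
$F(x)=f(x)/(xf(n_0))$. The polynomial bound shows that $F(x)\le(cL)^a$ for
$1\le x\le cL$. Together with (\ref{eq:rec2}) it also shows that
\[
F(x)\le bc^2F(bcx/L)+bc\,(cL)^a\qquad(x\ge cL).
\]
Each application of this inequality divides $x$ by at least $e^{\sqrt{\log n}}$.
Starting from $x=n$, we arrive below $cL$ after $s\le\sqrt{\log n}+1$
applications. Hence
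\[
F(n)\le(s+1)(bc^2)^s\,bc\,(cL)^a,
\]
and the logarithm of the right side is $O(\sqrt{\log n})$.
\end{proof}

\bigskip

We treat the finite groups together. Let $\cO$ be $\F_q[[t]]$ or $\Z_p$, and in
the second case put $t=p$. Let $G=SL_d(\cO)$ and $G_n=SL_d(\cO/t^n\cO)$. The
reduction map $G\to G_n$ is onto. Fix a subset $X\subseteq G$. Let $f(n)$ be
the least $\ell\ge1$ such that every element of $G$ is congruent modulo $t^n$
to a word of length at most $\ell$ in $X\cup X^{-1}$, with $f(n)=\infty$ if
there is none. In proving an upper bound in terms of $f$, we may assume that
the values of $f$ occurring in the bound are finite.

We write $[E,B]=EB-BE$, and $E_{ij}$ for the matrix units. An element $g\in G$
is a \emph{seed of depth $\nu$} if
\[
g=z(1+t^\nu B),\qquad z\in\cO^\times,\quad B\in M_d(\cO),
\]
and there is $E\in M_d(\cO)$ with $E^2=0$ such that the $G$-conjugates of
$[E,B]$ span the $\cO$-module $\fsl_d(\cO)$ of traceless matrices. By
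Nakayama's lemma, it is enough to check the spanning condition modulo $t$.

The next lemma says that correcting $m$ digits next to a seed needs conjugating
elements that are accurate to only $m+1$ digits.

\begin{lemma}\label{lem:correct}
Let the word $g$ be a seed of depth $\nu$, and let $1\le m<\nu$. Then every
$h\in G$ with $h\equiv1\pmod{t^{\nu+1}}$ is congruent modulo $t^{\nu+m+1}$ to a
word of length at most
\[
(d^2-1)\bigl(4f(m+1)+2|g|\bigr).
\]
\end{lemma}

\begin{proof}
Put $r=d^2-1$. A spanning set of a free module over a local ring contains a
basis. So we can choose $y_1,\dots,y_r\in G$ such that the matrices
$y_i[E,B]y_i^{-1}$ form a basis of $\fsl_d(\cO)$. For $s\in\cO$ we have
$1+sE\in G$ and
\[
(1+sE)B(1+sE)^{-1}-B=s[E,B]-s^2EBE.
\]
Define $\Phi:\cO^r\to\fsl_d(\cO)$ by
\[
\Phi(s_1,\dots,s_r)=\sum_{i=1}^r y_i\bigl(s_i[E,B]-s_i^2EBE\bigr)y_i^{-1}.
\]
In our basis, $\Phi$ has the form $s\mapsto s+Q(s)$, where $Q$ is homogeneous
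quadratic with coefficients in $\cO$. Since $Q$ is a contraction of $(t\cO)^r$,
the map $\Phi$ sends $(t\cO)^r$ onto $t\,\fsl_d(\cO)$.

Write $h=1+t^\nu H$ with $H\in tM_d(\cO)$. From $\det h=1$ we get
$\tr H\equiv0\pmod{t^\nu}$. Hence $H_0=H-(\tr H)E_{11}$ lies in
$t\,\fsl_d(\cO)$, and $h\equiv1+t^\nu H_0\pmod{t^{2\nu}}$. Solve
$\Phi(s)=H_0$, and choose words $u_i,v_i$ of length at most $f(m+1)$ with
\[
u_i\equiv y_i(1+s_iE),\qquad v_i\equiv y_i\pmod{t^{m+1}}.
\]
Consider the word
\[
w=\prod_{i=1}^r(u_igu_i^{-1})(v_ig^{-1}v_i^{-1}),
\]
which has the stated length. The scalars $z$ cancel, so
\[
w\equiv1+t^\nu\sum_{i=1}^r\bigl(u_iBu_i^{-1}-v_iBv_i^{-1}\bigr)\pmod{t^{2\nu}}.
\]
The sum is congruent to $\Phi(s)=H_0$ modulo $t^{m+1}$. As $\nu+m+1\le2\nu$, it
follows that $w\equiv h\pmod{t^{\nu+m+1}}$.
\end{proof}

\bigskip

\begin{lemma}\label{lem:seeds}
Let $b\ge2$ and $\kappa,c_0\ge1$ be integers. Suppose that for every $j\ge2$
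and every power $N$ of $b$, some word of length at most $c_0Nf(j\kappa+1)$ is a
seed of depth $j\kappa N$. Then (\ref{eq:rec}) holds, with $c$ depending only
on $d$, $\kappa$ and $c_0$.
\end{lemma}

\begin{proof}
Let $L\ge2$ and put $m=\kappa N$. Given $T\in G$, choose a word $w$ of length at
most $f(2m+1)$ that is congruent to $T$ modulo $t^{2m+1}$. For
$j=2,\dots,L-1$ in turn, apply Lemma~\ref{lem:correct} to $h=w^{-1}T$ and a
seed of depth $jm$, and append the resulting word to $w$. This raises the
precision from $t^{jm+1}$ to $t^{(j+1)m+1}$. At the end $w\equiv T$ modulo
$t^{Lm+1}$. Therefore
\[
f(LN)\le f(3\kappa N)+L(d^2-1)\bigl(4f(3\kappa N)+2c_0Nf(\kappa L)\bigr),
\]
and we may take $c=\max(3\kappa,\,4c_0d^2)$.
\end{proof}

\bigskip

\noindent\textbf{Proof of Theorem~\ref{thm:charp}.}
Let $\cO=\F_q[[t]]$ have characteristic $p$. Write $d=\kappa u$, where $\kappa$
is a power of $p$ and $p\nmid u$. We verify the hypothesis of
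Lemma~\ref{lem:seeds} with $b=p$ and $c_0=1$, for an arbitrary $X\subseteq G$.

Given $j$, put $\lambda=1+t^j$. Then
$\lambda^d=(1+t^{j\kappa})^u\equiv1+ut^{j\kappa}\pmod{t^{j\kappa+1}}$. Choose a
word $h$ of length at most $f(j\kappa+1)$ with
\[
h\equiv\lambda^{-1}\diag(\lambda^d,1,\dots,1)\pmod{t^{j\kappa+1}}.
\]
Then $\lambda h=1+t^{j\kappa}D$ for a matrix $D\equiv uE_{11}\pmod t$. If $N$ is
a power of $p$, the binomial theorem gives the exact identity
\[
h^N=\lambda^{-N}\bigl(1+t^{j\kappa N}D^N\bigr).
\]
Modulo $t$ we have $[E_{12},D^N]\equiv-u^NE_{12}$, a nonzero multiple of
$E_{12}$. The conjugates of $E_{12}$ under $SL_d(\F_q)$ span $\fsl_d(\F_q)$.
Indeed, signed permutation matrices produce every $E_{ik}$ with $i\ne k$, up to
sign, and
\[
(1+E_{ki})E_{ik}(1-E_{ki})=E_{ik}-E_{ki}+E_{kk}-E_{ii}.
\]
So $h^N$ is a seed of depth $j\kappa N$ and of length at most
$Nf(j\kappa+1)$.

By Lemmas~\ref{lem:seeds} and~\ref{lem:rec},
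\begin{equation}\label{eq:final}
f(n)\le f(n_0)\,n\,e^{A\sqrt{\log n}},
\end{equation}
where $n_0$ and $A$ do not depend on $X$. Now take any generating set of $G_n$
and lift it to a set $X\subseteq G$. If $n\ge n_0$ then $X$ generates $G_{n_0}$,
so $f(n_0)\le|G_{n_0}|$. If $n<n_0$ then the diameter is at most $|G_{n_0}|$
in any case. Increasing $A$ absorbs this constant.
\QED

\bigskip

Inequality (\ref{eq:final}) also shows that a subset of $G$ which generates
$G_{n_0}$ generates every $G_n$. This justifies the statement, made after the
theorem, that the number of generators is bounded.

Over $\Z_p$, a $p$-th power gains a single digit, so another source of seeds is
needed. It is the substitution $U\mapsto URU^{-1}$, where $R$ is the special
generator.

\bigskip

\noindent\textbf{Proof of Theorem~\ref{thm:padic}.}
Let $\cO=\Z_p$ and $d=2$. The kernel of $G\to G_n$ is a pro-$p$ group and $p$
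is odd, so the given element of order $8$ lifts to an element $R\in G$ of order
$8$. Lift the other generators arbitrarily. We verify the hypothesis of
Lemma~\ref{lem:seeds} with $b=2$, $\kappa=1$ and $c_0=12$. The theorem then
follows from (\ref{eq:final}) as before.

The only involution in $G$ is $-1$. So $I=R^2$ satisfies $I^2=-1$ and
$\tr I=0$. By Cayley--Hamilton, $\tau R=1+I$ with $\tau=\tr R$, and taking
traces gives $\tau^2=2$. For $U\in G$ put
\[
K=UIU^{-1},\qquad x(U)=-\tfrac12\tr(IK).
\]
We claim that
\begin{equation}\label{eq:square1}
x(URU^{-1})=x(U)^2.
\end{equation}
Indeed, $URU^{-1}=(1+K)/\tau$, and this matrix conjugates $I$ to
\[
K'=\tfrac12(1+K)I(1-K)=\tfrac12(I+KI-IK-KIK).
\]
We have $\tr K=0$ and $\tr((IK)^2)=4x(U)^2-2$. Hence
\[
\tr(IK')=\tfrac12\bigl(-2-\tr((IK)^2)\bigr)=-2x(U)^2,
\]
as claimed.

Next we find, for each $j\ge1$, an element $V\in G$ with $x(V)=p^j$. The
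determinant is a unimodular quadratic form on $\fsl_2(\Z_p)$, and $\det I=1$.
Its restriction to the orthogonal complement of $I$ is a unimodular binary
form. Such a form represents $1$ modulo $p$, and therefore over $\Z_p$. This
gives a traceless $M$ with $M^2=-1$ and $MI=-IM$. Since $2$ and $1\pm p^j$ are
squares in $\Z_p$, there are $\alpha,\beta\in\Z_p$ with
\[
\alpha^2=\tfrac12(1+p^j),\qquad\beta^2=\tfrac12(1-p^j).
\]
The matrix $V=\alpha+\beta M$ has determinant $1$, and
$VIV^{-1}=(\alpha^2-\beta^2+2\alpha\beta M)I$. So $x(V)=\alpha^2-\beta^2=p^j$.

Choose a word $U_0\equiv V\pmod{p^{j+1}}$ of length at most $f(j+1)$. Then
$x(U_0)$ is $p^j$ times a unit. Define $U_{k+1}=U_kRU_k^{-1}$ and let $N=2^k$.
Then $|U_k|+1\le N(|U_0|+1)$, and by (\ref{eq:square1}) the number $x=x(U_k)$
is $p^{jN}$ times a unit. With $K=U_kIU_k^{-1}$, Cayley--Hamilton gives
\[
g:=(IK)^2=-(1+2x\,IK)=-(1+p^{jN}B),
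\]
where $B$ is a unit multiple of $IK$. Modulo $p$, the matrix $B$ is invertible
and traceless, so it is not scalar. Hence $[E,B]\not\equiv0\pmod p$ for
$E=E_{12}$ or $E=E_{21}$. For odd $p$, the $SL_2(\F_p)$-module $\fsl_2(\F_p)$
is irreducible. Thus $g$ is a seed of depth $jN$, and
$|g|\le8+4|U_k|\le12Nf(j+1)$.
\QED

\bigskip

From now on $G=SU(d)$, and $\|\cdot\|$ is the operator norm. The set $X$ is as
in Theorem~\ref{thm:unitary}. Adding a fixed word to $X$ changes lengths by a
bounded factor, so we assume that $X$ contains a quarter-turn $R$. Thus
\[
R=\zeta\,\frac{1-iJ}{\sqrt2},
\]
where $|\zeta|=1$ and $J\ne\pm1$ is a Hermitian involution. Let $f(n)$ be the
least $\ell\ge1$ such that every element of $G$ is within $2^{-n}$ of a word of
length at most $\ell$. It is finite, by density and compactness.

We need analogues of the seeds and of Lemma~\ref{lem:correct}.

\begin{lemma}\label{lem:useed}
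Let $k\ge2$ and let $N$ be a power of $2$. There is a word $g$ of length at
most $32Nf(k+2)$ such that
\[
2^{-(k+1)N}\le\|g-1\|\le4\cdot2^{-(k-1)N}.
\]
\end{lemma}

\begin{proof}
For $U\in G$ put $K=UJU^{-1}$, and consider the Hermitian matrix
\[
Y(U)=\tfrac12(JK+KJ).
\]
The matrix $URU^{-1}=\zeta(1-iK)/\sqrt2$ conjugates $J$ to
\[
K'=\tfrac12(J+iJK-iKJ+KJK).
\]
Using $J^2=K^2=1$, we find
\[
JK'+K'J=\tfrac12(2+JKJK+KJKJ)=\tfrac12(JK+KJ)^2.
\]
In other words,
\begin{equation}\label{eq:square2}
Y(URU^{-1})=Y(U)^2.
\end{equation}

Let the eigenspaces of $J$ have dimensions $r\le d-r$. Split $\mathbb C^d$
orthogonally into $r$ planes on which $J=\diag(1,-1)$, and a subspace of
dimension $d-2r$ on which $J$ is scalar. Let $V\in G$ fix that subspace
pointwise and rotate each plane through an angle $\phi$ with
$\cos2\phi=2^{-k}$. Then $Y(V)$ equals $2^{-k}$ on the planes and $1$ on the
subspace.

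Choose a word $U_0$ of length at most $f(k+2)$ with
$\|U_0-V\|\le2^{-k-2}$. Then $\|Y(U_0)-Y(V)\|\le2^{-k-1}$. By Weyl's
inequality, $2r$ of the eigenvalues of $Y(U_0)$ lie in $[2^{-k-1},2^{-k+1}]$.
The other $d-2r$ eigenvalues are exactly $1$. To see this, note that $J$ and
$U_0JU_0^{-1}$ have eigenspaces of dimension $d-r$ for the same eigenvalue.
These meet in dimension at least $d-2r$, and $Y(U_0)$ is the identity on the
intersection.

Define $U_{j+1}=U_jRU_j^{-1}$ and let $N=2^j$. Then $|U_j|+1\le N(|U_0|+1)$,
and $Y(U_j)=Y(U_0)^N$ by (\ref{eq:square2}). Put
\[
W=R^2U_jR^{-2}U_j^{-1}=J\,U_jJU_j^{-1},\qquad g=W^4.
\]
We have $W+W^{-1}=2Y(U_j)$. So if $e^{i\psi}$ is an eigenvalue of $W$, then
$y=\cos\psi$ is either $1$ or lies in $[2^{-(k+1)N},2^{-(k-1)N}]$, and the
second case occurs. Now
\[
|e^{4i\psi}-1|=4y\sqrt{1-y^2}.
\]
This vanishes for $y=1$, and lies between $y$ and $4y$ for $0<y\le1/2$. The
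bounds on $\|g-1\|$ follow. Finally, $|g|\le16+8|U_j|\le32Nf(k+2)$.
\end{proof}

\bigskip

\begin{lemma}\label{lem:ucorrect}
There is a constant $C_d$ with the following property. Let $g$ be a word with
$0<\delta=\|g-1\|\le1/d$, and let $m\ge1$. Then every $h\in G$ with
$\|h-1\|\le\delta/(4d)$ is within $C_d(\delta^2+2^{-m}\delta)$ of a word of
length at most
\[
(d-1)\bigl(4f(m)+2|g|\bigr).
\]
\end{lemma}

\begin{proof}
Write $g=\exp\xi$ and $h=\exp\eta$, using principal logarithms. Then $\xi$ and
$\eta$ are skew-Hermitian, with $\delta\le\|\xi\|\le2\delta$ and
$\|\eta\|\le\delta/(2d)$. Their traces lie in $2\pi i\Z$ and have absolute
value at most $2$, so they vanish. Let $\Delta$ be the difference between the
largest and the smallest eigenvalue of $-i\xi$. As the trace is zero,
$\Delta\ge\delta$.

Conjugate $\xi$ by the rotations through $\phi$ and $-\phi$ in the plane of two
extreme eigenvectors. The difference of the two conjugates is zero on the
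orthogonal complement of the plane. On the plane it has eigenvalues
$\pm i\Delta\sin2\phi$. Consequently, if $e,e'$ are orthonormal vectors and
$|s|\le\delta$, then $is(ee^*-e'e'^*)$ is a difference of two $G$-conjugates
of $\xi$.

Take an orthonormal eigenbasis $e_1,\dots,e_d$ of $\eta$, with eigenvalues
$i\theta_1,\dots,i\theta_d$. Put $s_l=\theta_1+\dots+\theta_l$, so that
$|s_l|\le\delta/2$ and $s_d=0$. Then
\begin{equation}\label{eq:decomp}
\eta=\sum_{l=1}^{d-1}is_l(e_le_l^*-e_{l+1}e_{l+1}^*)
=\sum_{l=1}^{d-1}\bigl(a_l\xi a_l^{-1}-b_l\xi b_l^{-1}\bigr)
\end{equation}
for suitable $a_l,b_l\in G$. Choose words $u_l,v_l$ of length at most $f(m)$
within $2^{-m}$ of $a_l,b_l$. With implied constants depending only on $d$,
\begin{align*}
\prod_{l=1}^{d-1}(u_lgu_l^{-1})(v_lg^{-1}v_l^{-1})
&=1+\sum_{l=1}^{d-1}\bigl(u_l\xi u_l^{-1}-v_l\xi v_l^{-1}\bigr)+O(\delta^2)\\
&=1+\eta+O(\delta^2+2^{-m}\delta).
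\end{align*}
Since $h=1+\eta+O(\delta^2)$, this word has the required properties.
\end{proof}

\bigskip

\noindent\textbf{Proof of Theorem~\ref{thm:unitary}.}
Let $L\ge9$, and let $N$ be a power of $2$ with $2^N\ge\max(4d,20C_d)$. Given
$T\in G$, start with a word of length at most $f(8N)$ within $2^{-8N}$ of $T$.

Suppose that $6\le k\le L-3$ and that the current word $w$ satisfies
$\|w-T\|\le2^{-(k+2)N}$. Take $g$ from Lemma~\ref{lem:useed}, and put
$\delta=\|g-1\|$ and $h=w^{-1}T$. Then $\delta\le1/d$ and
$\|h-1\|\le2^{-N}\delta\le\delta/(4d)$. Apply Lemma~\ref{lem:ucorrect} with
$m=5N$, and append the resulting word to $w$. Since $2(k-1)\ge k+4$, the new
error is at most
\[
C_d\bigl(16\cdot2^{-2(k-1)N}+4\cdot2^{-(k+4)N}\bigr)
\le20C_d\,2^{-(k+4)N}\le2^{-(k+3)N}.
\]
After the step $k=L-3$ the error is at most $2^{-LN}$. Therefore
\[
f(LN)\le f(8N)+L(d-1)\bigl(4f(5N)+64Nf(L)\bigr).
\]
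This implies (\ref{eq:rec}) with $b=2$ and with $c$ depending only on $d$.
Lemma~\ref{lem:rec} gives the bound on the length.

It remains to bound the running time. The construction is a recursive
procedure. To reach $LN$ bits, it calls itself $O(L)$ times for at most $8N$
bits, and fewer than $L$ times for at most $L$ bits. We choose $L$ and $N$ as in
the proof of Lemma~\ref{lem:rec}, using the constant value $L=2bc$ for the
calls that are covered there by the polynomial bound. Requests for at most
$n_0$ bits are answered from a fixed finite net of words. The length of the
output and the number of calls then both satisfy (\ref{eq:rec}), after
enlarging $c$ in the case of the calls. So both are $n^{1+o(1)}$.

Apart from making calls, the procedure multiplies matrices along words, takes
logarithms near the identity, diagonalizes Hermitian matrices, and evaluates
inverse trigonometric functions on $[-1/2,1/2]$. For fixed $d$, each of these
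operations can be done to $O(n)$ bits in polynomial time. For diagonalization
this means finding a unitary basis in which the off-diagonal part is
$2^{-\Omega(n)}$, with any prescribed constant; we never need to approximate
particular eigenvectors. This accuracy suffices. Throughout we have
$2^{-m}\delta\ge2^{-O(n)}$, and an error of at most $2^{-m}\delta$ in
(\ref{eq:decomp}) only increases $C_d$ by $1$. Rounding errors in the targets
of recursive calls are absorbed by asking for one more bit.
\QED

\bigskip

\noindent\textbf{Remark}. Our results fall short of a logarithmic bound by the
factor $e^{A\sqrt{\log n}}$. It arises because each level of the recursion
loses a constant factor: for instance, every conjugating word is written down
together with its inverse. We do not know whether the groups of
Theorem~\ref{thm:charp} have worst diameter $O(n)$.

Nor can we remove the special generator from Theorems~\ref{thm:padic}
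and~\ref{thm:unitary}. It is used only to construct the seeds, through the
identities (\ref{eq:square1}) and (\ref{eq:square2}). An approximate
quarter-turn will not do, since its error enters these identities additively
at every step. Whether seeds of almost linear length exist for arbitrary
generators in characteristic zero remains open.

\bigskip

\end{document}
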